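\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{condition}{Condition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\XX}{\mathbb X}
\newcommand{\DD}{\mathcal D}
\newcommand{\bu}{\mathbf u}
\newcommand{\bff}{\mathbf f}
\newcommand{\bA}{\mathbf A}
\newcommand{\lb}{\bar\ell}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\title{L\'evy Approximation and Local Limit Theorems for Products of Random Matrices without Moment Conditions}
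\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G_n=A_n\cdots A_1$ be a product of independent and identically distributed matrices of size at least two, which are either strongly irreducible and proximal, or nonnegative, contracting and non-arithmetic. We assume nothing about moments or tails. We construct a L\'evy process $Y$ such that the total variation distance between $Y_n$ and $\log\|G_n\|+U$ tends to zero, for any independent noise $U$ with a density. The same holds for the norm cocycle, for the spectral radius, and for the Cartan and Jordan projections of every Zariski dense random walk on a real semisimple group. We deduce that every full limit law is operator-stable and comes with a local limit theorem. For unimodular matrices we determine the domains of attraction of the stable laws.
\end{abstract}

\section{Introduction and main results}

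Let $(A_n)_{n\ge1}$ be independent and identically distributed (i.i.d.) real random matrices with law $\mu$, and put $G_n=A_n\cdots A_1$. To follow several norms at once, we allow every matrix to be block diagonal, $g=(g^1,\dots,g^r)$, with \emph{components} $g^i$ of size $d_i\times d_i$. The case $r=1$ is that of a single matrix. Norms are Euclidean, and $\varrho$ denotes the spectral radius. For a family of lines $x=(x^1,\dots,x^r)$, represented by unit vectors, let $g\cdot x$ be the family of their images. Define vectors of $\R^r$ by
\[
\sigma(g,x)=\big(\log|g^ix^i|\big)_i,\qquad \kappa(g)=\big(\log\|g^i\|\big)_i,\qquad \lambda(g)=\big(\log\varrho(g^i)\big)_i,\qquad S_n^x=\sigma(G_n,x).
\]

A guiding question since Furstenberg and Kesten \cite{FK} is how much of the limit theory of independent sums remains true for these quantities. The central limit theorem is due to Le Page \cite{LP} under an exponential moment, to Benoist and Quint \cite{BQclt} under a second moment, and to Hennion \cite{Hen} for nonnegative matrices. Berry--Esseen bounds under a moment of order $2+\delta$ are given by Cai, Shao, Xiao and Zhang \cite{CSXZ}. Local limit theorems for invertible matrices were proved under an exponential moment in \cite{LP,BQ,GQX,BM}, and under a second moment for $\mathrm{SL}_2(\mathbb C)$ in \cite{DKW}.

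Less is known when the variance is infinite. For nonnegative matrices with regularly varying tails, Hennion and Herv\'e \cite{HH} proved convergence to a stable law. Mei and Liu \cite{ML} added the joint convergence with the direction, a local limit theorem and exact rates. For invertible matrices, P\'eneau \cite{Pen2} proved convergence to a stable law for the norm and the Cartan projection.

Each of these theorems starts from a moment condition or from regular variation. We show that, without any such hypothesis, $S_n^x$, $\kappa(G_n)$ and $\lambda(G_n)$ are asymptotically distributed as one and the same sum of i.i.d.\ vectors. The approximation holds in total variation, down to any fixed scale. Questions on limit laws, local limit theorems and domains of attraction are thereby reduced to the commutative case.

\subsection{Approximation by a L\'evy process}

A matrix is \emph{proximal} if it has a unique eigenvalue of largest modulus and this eigenvalue is simple. A semigroup is \emph{strongly irreducible} if it preserves no finite union of nonzero proper subspaces.

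\begin{condition}[Contraction]\label{C1}
For each $i\le r$, one of the following holds.
\begin{enumerate}
\item[(a)] $A_1^i$ is almost surely (a.s.) invertible, and the support of its law generates a strongly irreducible semigroup containing a proximal matrix.
\item[(b)] $A_1^i$ is a.s.\ nonnegative with no zero row or column, and for some $n$ all entries of $G_n^i$ are positive with positive probability.
\end{enumerate}
\end{condition}

Let $\XX=\prod_i\XX_i$, where $\XX_i$ is the projective space in case (a) and the set of lines spanned by nonnegative vectors in case (b). The distance $\mathbf d(x,y)$ is the largest of the angles between $x^i$ and $y^i$. There is a unique $\mu$-stationary probability measure $\nu$ on $\XX$ (Proposition \ref{contraction}).

The support of $\mu$ is taken among the matrices whose components are invertible in case (a), and nonnegative without zero row or column in case (b). A \emph{word} $w=(g_1,\dots,g_m)$ has length $\ell(w)=m$ and acts through the product $g_m\cdots g_1$. We call it proximal if each component of this product is proximal in case (a) and has positive entries in case (b).

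\begin{condition}[Non-arithmeticity]\label{C2}
The vectors $(\lambda(h),\ell(h))$, where $h$ ranges over the proximal words with letters in $\supp\mu$, generate a dense subgroup of $\R^r\times\Z$.
\end{condition}

For $r=d_1=1$, this says that $\log|A_1|$ is non-lattice.

\begin{remark}\label{semisimple}
Let $\mu$ be \emph{any} probability measure on a noncompact connected semisimple real algebraic group whose support generates a Zariski dense semigroup. There are representations satisfying Condition \ref{C1}(a), and Euclidean norms on them, for which $\kappa$ and $\lambda$ are the Cartan and Jordan projections written in a basis \cite[Chapter 6]{BQ}. For $\mathrm{SL}_d(\R)$ one takes the exterior powers, so that $\kappa$ encodes all the singular values.

A theorem of Benoist \cite[Theorem 7.4]{BQ} states that the vectors $\lambda(gh)-\lambda(g)-\lambda(h)$, with $g$, $h$, $gh$ in the semigroup and proximal in every component, generate a dense subgroup of $\R^r$. Proximal words of every large length exist by Lemma \ref{boundary}. Hence Condition \ref{C2} holds automatically. It also holds when $r=1$, $d_1\ge2$ and Condition \ref{C1}(a) is satisfied: apply the same theorem to the identity component of the Zariski closure modulo its centre.
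\end{remark}

Write $\bA_{n,m}=(A_1,\dots,A_m,A_{n-m+1},\dots,A_n)$, and let $\|\cdot\|_{\rm TV}$ be the total variation norm.

\begin{theorem}[L\'evy approximation in total variation]\label{main}
Assume Conditions \ref{C1} and \ref{C2}. There is a L\'evy process $(Y_s)_{s\ge0}$ in $\R^r$, the sum of a nondegenerate Brownian motion with drift and of a compound Poisson process, with the following property. Let $Z_n$ be any one of $S_n^x$, $\kappa(G_n)$, $\lambda(G_n)$. Let $U$ be a random vector with a density, independent of $(A_n)$. Then for every $m\ge0$, uniformly in $x\in\XX$,
\begin{equation}\label{TV}
\lim_{n\to\infty}\big\|\Law(\bA_{n,m},Z_n+U)-\mu^{\otimes 2m}\otimes\Law(Y_n)\big\|_{\rm TV}=0 .
\end{equation}
In particular, uniformly in $x$ and over all convex Borel sets $\mathcal C\subset\R^r$,
\begin{equation}\label{convex}
\PP(Z_n\in\mathcal C)-\PP(Y_n\in\mathcal C)\to0 .
\end{equation}
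\end{theorem}

The process $Y$ is given by \eqref{defY}. No normalization appears in the theorem, and it also covers laws that lie in no domain of attraction. The noise cannot be omitted in \eqref{TV}, since $Z_n$ may be discrete. For independent sums, approximation by infinitely divisible laws without tail assumptions goes back to Prokhorov \cite{Pro} and Kolmogorov \cite{Kol}. We know of no earlier statement of this kind for products of matrices.

\subsection{Local limit theorems}

Let $p_s$ be the density of $Y_s$. The next result is the uniform counterpart of \eqref{TV}.

\begin{theorem}[Local approximation]\label{local}
Assume Conditions \ref{C1} and \ref{C2}, and let $Z_n$ be $S_n^x$ or $\kappa(G_n)$. There is $c\in(0,1]$ such that, for every continuous compactly supported $\varphi:\XX\times\R^r\to\R$,
\[
\sup_{x\in\XX,\;y\in\R^r}\Big|\E\,\varphi(G_n\cdot x,Z_n-y)-\int\E\,\varphi(x',Y_n-y)\,\nu(dx')\Big|=o\big(\|p_{cn}\|_\infty\big).
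\]
\end{theorem}

A law on $\R^r$ is \emph{full} if no affine hyperplane carries it. It is \emph{operator-stable} if it is a limit of affinely normalized i.i.d.\ sums; for $r=1$ this means stable.

\begin{theorem}[Every limit theorem is local]\label{stone}
Assume Conditions \ref{C1} and \ref{C2}. Suppose that $N_n(\kappa(G_n)-b_n)$ converges in law to a full law $\rho$, for some $N_n\in\mathrm{GL}_r(\R)$ and $b_n\in\R^r$. Then $\rho$ is operator-stable and has a bounded continuous density $p$. For $Z_n$ and $\varphi$ as in Theorem \ref{local},
\[
\lim_{n\to\infty}\sup_{x,y}\Big|\frac{\E\,\varphi(G_n\cdot x,Z_n-y)}{|\det N_n|}-p\big(N_n(y-b_n)\big)\iint\varphi(x',z)\,\nu(dx')\,dz\Big|=0 .
\]
\end{theorem}

For $r=1$ and nonnegative matrices with tails of index $\alpha<2$, this is the local limit theorem of \cite{ML}, up to the choice of the norm, of the test functions and of the form of non-arithmeticity. For invertible matrices it gives the local version of the stable limit theorems of \cite{Pen2} whenever the limit is full. It also allows different indices in different directions. We obtain no rates, so the second order expansions of \cite{ML} are not recovered.

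\subsection{Domains of attraction}

\begin{theorem}[Necessary and sufficient condition for convergence]\label{domain}
Assume Conditions \ref{C1} and \ref{C2}, with all components of type {\rm(a)} and of determinant $\pm1$. The following are equivalent.
\begin{enumerate}
\item There are $a_n>0$ and $b_n\in\R^r$ such that $(\kappa(G_n)-b_n)/a_n$ converges to a law that is not a point mass.
\item Either $\E|\kappa(A_1)|^2<\infty$, or $\kappa(A_1)$ lies in the domain of attraction of a stable law that is not a point mass.
\end{enumerate}
One can take $a_n=\sqrt n$ if and only if $\E|\kappa(A_1)|^2<\infty$. Otherwise the norming sequences $(a_n)$ and the limit laws are those of the sums $\sum_{k\le n}\kappa(A_k)$.
\end{theorem}

Sufficiency is due to Benoist and Quint \cite{BQclt} and P\'eneau \cite{Pen2}. The new part is necessity.

The proofs combine the following ideas. We cut $(A_n)$ into i.i.d.\ blocks that all contract one fixed ball. The construction imitates the regeneration times of Sznitman and Zerner \cite{SZ}, and is related to the pivotal times of Gou\"ezel \cite{Gou2} and P\'eneau \cite{Pen1,Pen2}. In case (a) it relies on the contraction theorem of \cite{Pen1}, which we state below. The blocks form a system of Gibbs--Markov type. Stable limits for such systems were studied through characteristic functions in \cite{AD,Gou1}, but characteristic functions alone do not control total variation when the tails are arbitrary. As in \cite{Pro,Kol}, we therefore separate the large blocks. The key step is that the remainder satisfies an approximate Gaussian local limit theorem \emph{conditionally on all the large blocks}, with a main term that does not depend on them.

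\section{Regeneration and the transfer operators $P^L_{t,u}$}

From now on Condition \ref{C1} is assumed. The constants $C,c>0$ may change from line to line. An event depending on $n$ is \emph{negligible} if its probability is at most $Ce^{-cn}$.

The singular value decomposition of a nonzero square matrix $H$ reads
\[
H=\|H\|(\bu\bff^T+H'),\qquad H'\bff=0,\quad H'^T\bu=0,
\]
with unit vectors $\bu=\bu(H)$ and $\bff=\bff(H)$. The number $\gamma(H)=\|H'\|$ is the ratio of the second singular value to the first.

\begin{proposition}\label{contraction}
\begin{enumerate}
\item There are $\theta_0\in(0,1)$ and random unit vectors $\bff^i_\infty$ such that, for each $i$,
\begin{gather}
\PP\big(\gamma(G_n^i)+\mathbf d(\bff(G_n^i),\bff^i_\infty)>\theta_0^n\big)\le C\theta_0^n,\label{exp}\\
\lim_{\varepsilon\to0}\ \sup_{x\in\XX}\PP\big(|\ip{\bff^i_\infty}{x^i}|\le\varepsilon\big)=0.\label{proper}
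\end{gather}
\item $\mathbf d(G_n\cdot x,G_n\cdot y)\to0$ in probability, uniformly in $x,y$. There is a unique stationary probability measure $\nu$, and $G_n\cdot x\to\nu$ in law, uniformly in $x$. In case {\rm(a)} the $i$-th marginal of $\nu$ charges no hyperplane.
\end{enumerate}
\end{proposition}

\begin{proof}
We drop the index $i$ and assume $d_i\ge2$, the case $d_i=1$ being trivial.

In case (a) we use P\'eneau's theorem \cite[Theorem 2]{Pen1}, which requires no moment. It states that for an i.i.d.\ sequence $(h_k)$ of invertible matrices with a strongly irreducible and proximal law, there are a random line $l_\infty$ and $c>0$ such that, for each vector $e\ne0$, the event
\[
\big\{\gamma(h_1\cdots h_n)>e^{-cn}\big\}\cup\big\{\mathbf d(h_1\cdots h_ne,l_\infty)>e^{-cn}\big\}
\]
is negligible. Apply it to $h_k=A_k^T$. For at least one basis vector $e$, the line of $G_n^Te$ is within $C\gamma(G_n)$ of $\bff(G_n)$. This gives \eqref{exp}. The law of $l_\infty$ is stationary, and a stationary measure of a strongly irreducible law charges no hyperplane \cite[Proposition III.2.3]{BL}. Now \eqref{proper} follows by compactness.

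In case (b), choose $n_0$ and $\Delta$ such that, with positive probability, $G_{n_0}^T$ is positive and maps $\R_+^{d}$ onto a cone of Hilbert diameter at most $\Delta$. By Birkhoff's theorem \cite{Bir}, such a factor contracts the Hilbert metric by $\tanh(\Delta/4)$, and no factor expands it. Outside a negligible event, a fixed proportion of the successive groups of $n_0$ factors are of this kind. The nested cones $G_n^T\R_+^d$ therefore shrink exponentially fast to a vector $\bff_\infty$ with positive entries. They contain the rows of $G_n$, which gives \eqref{exp}. Positivity of $\bff_\infty$ gives \eqref{proper}.

For Part 2, note that $\mathbf d(H\cdot x,\bu(H))\le\gamma(H)/|\ip{\bff(H)}{x}|$. With Part 1, this proves the first assertion. The others follow, since a stationary measure exists by compactness.
\end{proof}

Fix $x_*\in\supp\nu$. By Part 2, for each neighbourhood $O$ of $x_*$ and each $N$, there are $k$ and $c>0$ such that
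\begin{equation}\label{return}
\PP(G_k\cdot E\subset O)\ge c\qquad\text{for every }E\subset\XX\text{ with at most $N$ points}.
\end{equation}

The following lemma shows that the three choices of $Z_n$ differ only by boundary terms.

\begin{lemma}\label{boundary}
Let $Z_n$ be as in Theorem \ref{main} and let $\varepsilon>0$. For every large $m$ there is a measurable function $b$, bounded uniformly in $x$, such that
\[
\PP\big(|Z_n-S_n^{x_*}-b(\bA_{n,m})|>\varepsilon\big)\le\varepsilon\qquad(n\ge2m).
\]
Moreover, the word $(A_1,\dots,A_n)$ is proximal with probability tending to $1$.
\end{lemma}

\begin{proof}
In each component, as $\gamma(H)\to0$,
\[
|Hx|=\|H\|\big(|\ip{\bff}{x}|+o(1)\big),\qquad \varrho(H)=\|H\|\big(|\ip{\bff}{\bu}|+o(1)\big).
\]
Also $H$ is proximal if $\gamma(H)$ is small while $|\ip{\bff}{\bu}|$ stays bounded below. By Proposition \ref{contraction}, $\bff(G_n)$ and $\bu(G_n)$ are close in probability to $\bff(G_m)$ and $A_n\cdots A_{n-m+1}\cdot x_*$ when $m$ is large. These two directions are independent. By \eqref{proper}, all the scalar products above are thus bounded below in probability, uniformly in $x$. Taking logarithms and truncating gives $b$. In case (b), $G_n^i$ is a.s.\ positive for large $n$.
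\end{proof}

\subsection{Regeneration}

Let $B$ be a small closed ball of $\XX$ centred at $x_*$, and $B'$ the open ball of half its radius. Unless stated otherwise, Lipschitz constants are taken on $B$. For a word or sequence $(g_1,g_2,\dots)$ put
\[
\Lambda_j=\Lip\big(x\mapsto g_j\cdots g_1\cdot x\big)+\Lip\big(x\mapsto\sigma(g_j,g_{j-1}\cdots g_1\cdot x)\big)<\infty .
\]
Suppose that $|\ip{\bff(H)}{x}|\ge\varepsilon$ on one component of $B$. Then $x\mapsto H\cdot x$ is $C_\varepsilon\gamma(H)$-Lipschitz there, and
\[
\log|Hx|=\log\|H\|+\log|\ip{\bff}{x}|+\tfrac12\log\big(1+|H'x|^2/\ip{\bff}{x}^2\big),
\]
where the last term is also $C_\varepsilon\gamma(H)$-Lipschitz. Apply this to $G_{j-1}$ and $G_j$ and use \eqref{exp}. For each $\varepsilon>0$ we obtain
\begin{equation}\label{lip}
\PP\big(\Lambda_j>C_\varepsilon\theta_0^j,\ \ |G_{j-1}^ix^i|\ge\varepsilon\|G^i_{j-1}\|\text{ for all $i$ and all }x\in B\big)\le C_\varepsilon\theta_0^j .
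\end{equation}

Fix $\theta\in(\theta_0,1)$. By \eqref{proper}, we can choose $B$ so small that $\min_i\inf_{x\in B}|\ip{\bff^i_\infty}{x^i}|>0$ with positive probability. By \eqref{lip} and the Borel--Cantelli lemma, there is then $D_0\ge1$ such that the set of sequences
\[
\DD=\{\Lambda_j\le D_0\theta^j\text{ for all }j\ge1\}
\]
has positive probability. Put $D_1=D_0/(1-\theta)$. If a word $v$ satisfies these inequalities for $j\le\ell(v)$, then $\sigma(v,\cdot)$ is $D_1$-Lipschitz on $B$. Each component of $B$ contains a basis, so
\begin{equation}\label{aligned}
|\sigma(v,x)-\kappa(v)|\le C\qquad(x\in B).
\end{equation}
Together with \eqref{lip}, this gives
\begin{equation}\label{failure}
\PP\big(\Lambda_k\le D_0\theta^k\text{ for all }k<j,\ \ \Lambda_j>C\theta_0^j\big)\le C\theta_0^j .
\end{equation}

Call a word $w$ of length $m\ge1$ \emph{admissible} if
\[
\Lambda_j\le D_0\theta^j\quad(j\le m),\qquad w\cdot B\subset B,\qquad \Lip(x\mapsto w\cdot x)\le\theta^m .
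\]
By the chain rule, an admissible word followed by a sequence of $\DD$ is a sequence of $\DD$.

\begin{proposition}\label{regeneration}
Let $E\subset\XX$ have at most $N$ points. On an enlarged probability space, $(A_n)$ can be cut into independent words $W_0,W_1,W_2,\dots$, called blocks, such that:
\begin{enumerate}
\item $W_0\cdot E\subset B$, and $\{\ell(W_0)>n\}$ is negligible, with constants depending on $E$ only through $N$;
\item $W_1,W_2,\dots$ are admissible and have a common law $Q$, which does not depend on $E$, and $\{\ell(W_1)>n\}$ is negligible;
\item on admissible words of length $m$, we have $2^{-m}\mu^{\otimes m}\le Q\le\mu^{\otimes m}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Toss an independent fair coin at each time $m\ge1$. Suppose that a rule declares $m$ \emph{ready} or not according to $A_1,\dots,A_m$. At a ready time $m$ at which the coin shows heads and no test is running, start a test. The test follows $(A_{m+1},A_{m+2},\dots)$, and stops when this sequence violates one of the inequalities defining $\DD$. Let $T$ be the starting time of the test that never stops.

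The event $\{T=m\}$ is the intersection of $\{(A_{m+j})_{j\ge1}\in\DD\}$ with an event determined by the letters and coins up to time $m$. Hence, on $\{T<\infty\}$, the letters after $T$ have law $\PP(\cdot\mid\DD)$, the coins after $T$ are fresh, and both are independent of what precedes.

(1) To define $W_0=(A_1,\dots,A_T)$, declare $m$ ready when $G_m\cdot E\subset B$. By \eqref{return}, the waiting time for a new test has an exponential tail, uniformly in the past. Each test is endless with probability $\PP(\DD)$. Otherwise its duration has an exponential tail, by \eqref{failure}. So $T$ has an exponential tail.

(2) To define $W_1$ from a sequence of law $\PP(\cdot\mid\DD)$, declare $m$ ready when its first $m$ letters form an admissible word. Then $\{T=m\}\subset\DD$. The pair formed by $W_1$ and the remaining letters has law
\[
q(w)\,\mu^{\otimes m}(dw)\otimes\PP(\cdot\mid\DD),
\]
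where $q(w)$ is the probability, over the coins, that a test starts at the end of $w$. For admissible $w$ we have $q(w)\ge2^{-m}$, since the coins may show heads for the first time at $m$. This gives Part 3.

It remains to bound $T$ on $\DD$. By \eqref{failure}, outside a negligible event, $\Lambda_m\le C\theta_0^m$ for all $m\ge n$, and every test that starts by time $n$ and stops does so by time $2n$. In that case, for $n$ large, every $m\ge n$ with $G_m\cdot x_*\in B'$ is ready. So $T$ is unchanged if we modify the rule by declaring all such times ready. For the modified rule, apply the argument of (1) from the first time after $n$ at which no test is running. It shows that $\{T>3n\}\cap\DD$ is negligible. Iterating (2) gives $W_2,W_3,\dots$
\end{proof}

For an admissible word put $F(w)=\sigma(w,x_*)$. The next lemma shows that prescribed words can be inserted into a block.

\begin{lemma}\label{insertion}
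\begin{enumerate}
\item Let $h$ be a proximal word with letters in $\supp\mu$, and let $\eta>0$. There are sets $\mathcal W,\mathcal W'$ of positive $Q$-measure such that, for $w\in\mathcal W$, $w'\in\mathcal W'$ and $x\in B$,
\[
\mathbf d(w\cdot x,w'\cdot x)\le\eta,\qquad|\sigma(w,x)-\sigma(w',x)-\lambda(h)|\le\eta,\qquad\ell(w)-\ell(w')=\ell(h).
\]
\item If all components are of type {\rm(a)}, then $\PP(|\kappa(A_1)|>s)\le C\,Q(|F|>s-C)$ for all $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
A.s.\ on $\DD$ we have $\Lambda_m/\theta^m\to0$, by \eqref{failure}. Also $G_m\cdot x_*$ visits every neighbourhood of $x_*$ infinitely often, by \eqref{return}. So for each $\varepsilon>0$ there are $m$ and a set $\mathcal A$ of admissible words of length $m$, with $\mu^{\otimes m}(\mathcal A)>0$, each of which maps $B$ into the $\varepsilon$-neighbourhood of $x_*$ with Lipschitz constant at most $\varepsilon\theta^m$. Shrinking $\mathcal A$, we may assume that $\sigma(a,x)$ varies by at most $\varepsilon$ with $a\in\mathcal A$, for each $x\in B$.

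Let $\mathcal U$ be a family of words of bounded length that map $x_*$ into $B'$. Suppose that their quantities $\Lambda_j$, computed on a fixed neighbourhood of $x_*$, are uniformly bounded. If $\varepsilon$ is small, the chain rule shows that any $a\in\mathcal A$ followed by any $v\in\mathcal U$ is admissible. Part 3 of Proposition \ref{regeneration} then applies to these words.

(1) Let $x_h$ be the attracting point of $h$. By Proposition \ref{contraction} and \eqref{return}, there are words $v',v''$ with letters in $\supp\mu$ such that $v'\cdot x_*$ avoids the repelling hyperplanes of $h$ and $v''\cdot x_h\in B'$. Let $v_j$ consist of $v'$, then $j$ copies of $h$, then $v''$. As $j\to\infty$,
\[
v_j\cdot x_*\to v''\cdot x_h,\qquad\sigma(v_{j+1},x_*)-\sigma(v_j,x_*)\to\lambda(h).
\]
Fix $j$ large. Take for $\mathcal U$ the union of two small neighbourhoods of $v_{j+1}$ and $v_j$, and then take $\varepsilon$ small.

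(2) We have $|g^iy|\ge\|g^i\|\,|\ip{\bff(g^i)}{y}|$. By Part 2 of Proposition \ref{contraction}, there are $k$ and $\varepsilon_1>0$ such that, for every $g$, with probability at least $1/2$,
\[
|g^i(G_k\cdot x_*)^i|\ge\varepsilon_1\|g^i\|\quad\text{for all }i.
\]
Let $\mathcal U$ consist of the words $(v',g,v'')$ defined as follows. The letter $g$ is arbitrary. The word $v'$ has length $k$, lies in a large compact set and satisfies the displayed inequalities. The word $v''$ has a fixed length, lies in a large compact set and maps $g\cdot(v'\cdot x_*)$ into $B'$. By \eqref{return}, the allowed pairs $(v',v'')$ have probability bounded below, uniformly in $g$. The action of $g$ and the function $\sigma(g,\cdot)$ have uniformly bounded Lipschitz constants near $v'\cdot x_*$, so $\mathcal U$ is as required. Finally $|F(a,v',g,v'')-\kappa(g)|\le C$.
\end{proof}

\subsection{The transfer operators}

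From now on Condition \ref{C2} is also assumed. Let $t\in\R^r\setminus\{0\}$ and $u\in[-\pi,\pi]$. For an admissible word $w$ and a Lipschitz function $f$ on $B$, put
\[
P^{(w)}_{t,u}f(x)=e^{i\ip{t}{\sigma(w,x)}+iu\ell(w)}f(w\cdot x).
\]
For $L\le\infty$, let $Q_L=Q(\cdot\mid|F|\le L)$ and $P^L_{t,u}=\int P_{t,u}^{(w)}Q_L(dw)$. We use a frequency-dependent norm of the kind used by Dolgopyat \cite{Dol}:
\[
\|f\|_t=\max\Big(\|f\|_\infty,\frac{\Lip f}{D|t|}\Big),\qquad D=\frac{2D_1}{1-\theta}.
\]
Since $\Lip(P^{(w)}_{t,u}f)\le D_1|t|\,\|f\|_\infty+\theta\Lip f$, we have
\begin{equation}\label{LY}
\Lip(P^{(w)}_{t,u}f)\le\tfrac{1+\theta}2D|t|\,\|f\|_t,\qquad \|P^{(w)}_{t,u}\|_t\le1 .
\end{equation}
Also $\|e^{i\ip{t}{\sigma(v,\cdot)}}\|_t\le1$ whenever $v$ is an initial segment of a sequence of $\DD$. Put
\[
\omega_L(t,u)=|t|^2+u^2+\int_{|F|\le L}\big(1-\cos\ip tF\big)\,dQ .
\]

\begin{lemma}\label{fourier}
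For each $\tau>0$ there are $c>0$ and $L_\tau$ such that
\[
\|P^L_{t,u}\|_t\le e^{-c\,\omega_L(t,u)}\qquad\text{for all }L\in[L_\tau,\infty],\quad0<|t|\le\tau,\quad|u|\le\pi .
\]
\end{lemma}

\begin{proof}
The function $\omega_L$ is bounded on this range, uniformly in $L$. By \eqref{LY}, it is enough to bound the supremum norm. Let $\|f\|_t\le1$ and $x\in B$. Write $z(w)=P^{(w)}_{t,u}f(x)$ and $\epsilon=1-|\int z\,dQ_L|$. We must show that $\epsilon\ge c\,\omega_L(t,u)$. Put
\[
\chi(w,w')=2(1-|z(w)|)+|z(w)-z(w')| .
\]
As $|z|\le1$, we have $\iint\chi^2\,dQ_L\,dQ_L\le8\epsilon+4\operatorname{Var}(z)\le16\epsilon$. The triangle inequality gives
\begin{equation}\label{two}
\big|e^{i\ip{t}{\sigma(w,x)-\sigma(w',x)}+iu(\ell(w)-\ell(w'))}-1\big|\le\chi(w,w')+D|t|\,\mathbf d(w\cdot x,w'\cdot x).
\end{equation}

By Condition \ref{C2}, there are finitely many proximal words $h$ and $c_1>0$ such that
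\[
\max_h|e^{i\ip{t}{\lambda(h)}+iu\ell(h)}-1|\ge c_1(|t|+|u|)\qquad(|t|\le\tau,\ |u|\le\pi).
\]
Indeed, near the origin it suffices that the vectors $(\lambda(h),\ell(h))$ span $\R^{r+1}$, and elsewhere we use compactness. Apply Lemma \ref{insertion} to these words with $\eta=c_1/(2+2D)$. For $L$ large, the resulting sets have $Q_L$-measure bounded below. For the word $h$ attaining the maximum, \eqref{two} gives $\chi\ge c_1(|t|+|u|)/2$ on $\mathcal W\times\mathcal W'$. Hence $\epsilon\ge c(|t|^2+u^2)$.

Next restrict $w'$ to a set of positive measure on which $F$ and $\ell$ are bounded. By \eqref{two},
\[
|e^{i\ip{t}{F(w)}}-1|\le\chi(w,w')+C|t|+C|u|\,\ell(w).
\]
Squaring and integrating, we get $\int(1-\cos\ip tF)\,dQ_L\le C\epsilon+C(|t|^2+u^2)\le C\epsilon$.
\end{proof}

\section{The proof of Theorem \ref{main}}

\subsection{Auxiliary lemmas}

Let $W,W_1,W_2,\dots$ be independent with law $Q$. We write $F=F(W)$, $\ell=\ell(W)$, $\lb=\E\ell$ and $F_L=F\mathbf 1_{\{|F|\le L\}}$. Fix $X_0\in B$, $y_0\in\R^r$, and an initial segment $v$ of a sequence of $\DD$. Put $X_k=W_k\cdot X_{k-1}$ and
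\[
T_K=\sum_{k\le K}\ell(W_k),\qquad H_K=y_0+\sum_{k\le K}\sigma(W_k,X_{k-1})+\sigma(v,X_K).
\]
Call a block \emph{large} if $|F(W_k)|>L$, and \emph{small} otherwise. We take $L$ finite, and large enough that $\PP(|F|>L)\le1/4$. Split
\[
H_K=J_K+R_K,\qquad J_K=\sum_{k\le K}F(W_k)\mathbf 1_{\{|F(W_k)|>L\}} .
\]
Let $V_k=W_k$ if this block is large, and let $V_k$ be a dummy symbol otherwise. Let $\mathcal V$ be the $\sigma$-field generated by the $V_k$, and put
\[
\phi_K(t,u)=\E\big[e^{i\ip{t}{R_K}+iuT_K}\bigm|\mathcal V\big].
\]
Given $\mathcal V$, the small blocks are independent with law $Q_L$. Outside a negligible event, at least $K/2$ of the first $K$ blocks are small. In that case \eqref{LY} and Lemma \ref{fourier} give
\begin{equation}\label{decay}
|\phi_K(t,u)|\le e^{-cK\omega_L(t,u)}\qquad(|t|\le\tau,\ |u|\le\pi,\ L\ge L_\tau),
\end{equation}
with $c$ independent of $L$. We introduce the quadratic form
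\[
q_L(t,u)=|t|^2+u^2+\E\ip{t}{F_L}^2 .
\]
Note that $\omega_L\ge q_L/3$ when $|t|\le1/L$.

We begin with a central limit theorem for $(R_K,T_K)$, using Gordin's decomposition \cite{Gor}. The function $\sigma(w,x)-F(w)$ is bounded and Lipschitz in $x\in B$, uniformly in $w$. The Markov operator of $(X_k)$ contracts Lipschitz constants by the factor $\theta$. Solving the Poisson equation, we can write
\begin{equation}\label{gordin}
\sigma(w,x)=F(w)+m_*+\xi(w,x)+\psi(x)-\psi(w\cdot x).
\end{equation}
Here $m_*\in\R^r$, the functions $\psi$ and $\xi(w,\cdot)$ are uniformly bounded and Lipschitz, and $\E\,\xi(W,x)=0$ for every $x$. Put $m_L=\E F_L+m_*$. Let $X$ have the stationary law of $(X_k)$ and be independent of $W$.

\begin{lemma}\label{clt}
As $K\to\infty$, the vector $(R_K-Km_L,\,T_K-K\lb)/\sqrt K$ converges in law to the centred Gaussian vector with covariance form
\[
\Gamma_L(t,u)=\E\big(\ip{t}{F_L-\E F_L+\xi(W,X)}+u(\ell-\lb)\big)^2 .
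\]
For large $L$ we have $c\,q_L\le\Gamma_L\le Cq_L$, with $c$ and $C$ independent of $L$.
\end{lemma}

\begin{proof}
By \eqref{gordin}, the unnormalized vector is a martingale up to a bounded term. Its increments are dominated by $C_L\ell(W_k)$. Their conditional covariances are Lipschitz functions of $X_{k-1}$, whose averages converge because the chain is uniformly contracting. The martingale central limit theorem therefore applies. The upper bound on $\Gamma_L$ is clear. For the lower bound, evaluate \eqref{decay} at $(t,u)/\sqrt K$, take expectations and let $K\to\infty$.
\end{proof}

When the length rather than the number of blocks is fixed, the relevant covariance is
\[
\Sigma_L(t)=\lb^{-1}\,\Gamma_L\big(t,-\ip{t}{m_L}/\lb\big).
\]
Since $\ip t{m_L}^2\le Cq_L(t,0)$, Lemma \ref{clt} gives
\begin{equation}\label{compare}
c\,q_L(t,0)\le\Sigma_L(t)\le Cq_L(t,0).
\end{equation}
The next lemma shows that a single L\'evy process matches these covariances for all large truncation levels.

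\begin{lemma}\label{covariance}
There are $L_0$ and a positive definite quadratic form $\Sigma_*$ such that the forms
\[
\Sigma'_L(t)=\Sigma_*(t)+\lb^{-1}\,\E\big[\ip tF^2;\,L_0<|F|\le L\big]
\]
satisfy $\sup_{t\neq0}|\Sigma'_L(t)/\Sigma_L(t)-1|\to0$ as $L\to\infty$.
\end{lemma}

\begin{proof}
Put $\Xi=\xi(W,X)-m_*(\ell/\lb-1)$, a square integrable vector that does not depend on $L$. For $\Phi\in L^2$ let
\[
\zeta(\Phi,t)=\ip t\Xi-\ell\,\E\Phi/\lb,\qquad\Theta(\Phi,t)=2\E[\Phi\,\zeta(\Phi,t)]+\E\,\zeta(\Phi,t)^2 .
\]
Expanding the square in the definition of $\Sigma_L$ gives
\begin{equation}\label{expand}
\lb\,\Sigma_L(t)=\E\ip t{F_L}^2+\Theta(\ip t{F_L},t).
\end{equation}
The map $\zeta$ has finite rank. Hence $\Theta$ is sequentially continuous for the weak topology of $L^2\times\R^r$.

Let $E_0$ be the subspace of those $t$ for which $\E\ip tF^2<\infty$. Let $L\to\infty$ in \eqref{expand} and use \eqref{compare}. This shows that $\E\ip tF^2+\Theta(\ip tF,t)$ is positive definite on $E_0$. So for $L_0$ large the formula
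\[
\lb\,\Sigma_*(t)=\E\ip t{F_{L_0}}^2+\Theta(\ip tF,t)\qquad(t\in E_0)
\]
defines a positive definite form on $E_0$. Extend it to a positive definite form on $\R^r$.

By \eqref{compare}, it suffices to prove that $\Sigma_L(t_L)-\Sigma'_L(t_L)\to0$ along any sequence $L\to\infty$ with $q_L(t_L,0)=1$ and $t_L\to t$. The variables $\ip{t_L}{F_L}$ are bounded in $L^2$ and converge pointwise to $\ip tF$. Thus $t\in E_0$ and the convergence holds weakly in $L^2$. Therefore
\[
\lb\,\big(\Sigma_L(t_L)-\Sigma'_L(t_L)\big)=\Theta(\ip{t_L}{F_L},t_L)+\E\ip{t_L}{F_{L_0}}^2-\lb\,\Sigma_*(t_L)\to0 .\qedhere
\]
\end{proof}

We now define the L\'evy process $Y$ by $\E e^{i\ip t{Y_s}}=e^{-s\Psi(t)}$, where
\begin{equation}\label{defY}
\Psi(t)=-\frac{i\ip t{m_{L_0}}}{\lb}+\frac{\Sigma_*(t)}2+\frac1{\lb}\,\E\big[1-e^{i\ip tF};\,|F|>L_0\big].
\end{equation}
For $L>L_0$, write $Y_n=Y'_n+J'_n$, where $J'_n$ is the sum of the jumps of norm larger than $L$. The two terms are independent, and $Y'_n$ has mean $nm_L/\lb$ and covariance $n\Sigma'_L$. Let $\mathfrak n_n$ be the Gaussian density with mean $nm_L/\lb$ and covariance $n\Sigma_L$. The classical local limit theorem for densities applies to $Y'_n$. Together with Lemma \ref{covariance}, it gives
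\begin{equation}\label{Yside}
\lim_{L\to\infty}\limsup_{n\to\infty}\big\|p_n-\mathfrak n_n*\Law(J'_n)\big\|_1=0 .
\end{equation}

The next lemma is the conditional local limit theorem announced in the introduction. Let $U$ be independent of the blocks, with characteristic function supported in $\{|t|\le\tau\}$. Let $\mathfrak f_K(y,j)$ be the conditional density of $(R_K+U,T_K)$ on $\R^r\times\Z$, given $\mathcal V$. Let $\mathfrak g_K$ be the Gaussian density on $\R^{r+1}$ with mean $K(m_L,\lb)$ and covariance $K\Gamma_L$. Put
\[
\varepsilon_L=\E\big[\ell^2;\,|F|>L\big],
\]
so that $\PP(|F|>L)\le\varepsilon_L$ and $\varepsilon_L\to0$.

\begin{lemma}\label{conditional}
There is $C$, independent of $L$, such that for all large $L$
\[
\limsup_{K\to\infty}K^{(r+1)/2}\,\E\sup_{y,j}|\mathfrak f_K(y,j)-\mathfrak g_K(y,j)|\le C\,\varepsilon_L^{1/4}(\det\Sigma_L)^{-1/2}.
\]
\end{lemma}

\begin{proof}
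We first show that $\phi_K$ hardly depends on $\mathcal V$. Realize each small block $W_k$ as $W_k^\circ$, where the $W_k^\circ$ have law $Q_L$ and are independent of each other and of $\mathcal V$. Replace one $V_k$ by an independent copy $V_k'$. Nothing changes unless $V_k$ or $V'_k$ is a large block, which has probability at most $2\varepsilon_L$.

In that case the state $X_{k+j}$ moves by at most $C\theta^j$. Hence $\ip t{R_K}$ changes by at most $C|t|+|\ip t{F(W_k^\circ)}|$. The length $T_K$ changes by at most $\ell(W^\circ_k)$ plus the lengths of the large blocks among $V_k,V_k'$. The mean square change of $\phi_K(t,u)$ is thus at most $C\varepsilon_Lq_L(t,u)$. The Efron--Stein inequality \cite{Ste} yields
\begin{equation}\label{ES}
\E|\phi_K(t,u)-\E\phi_K(t,u)|^2\le C\varepsilon_LK\,q_L(t,u).
\end{equation}

Now write $\mathfrak f_K-\mathfrak g_K$ by Fourier inversion. The following contributions are exponentially small in $K$: that of the event on which \eqref{decay} fails, that of the frequencies $|t|>1/L$, and that of the frequencies $|u|>\pi$ for $\mathfrak g_K$. In the remaining integral, replace $(t,u)$ by $(t,u)/\sqrt K$. By \eqref{decay} and Lemma \ref{clt}, the integrand is at most $2e^{-cq_L(t,u)}$. By \eqref{ES} and Lemma \ref{clt}, its expectation has upper limit at most $C(\varepsilon_Lq_L(t,u))^{1/2}$. By Fatou's lemma, the upper limit in the statement is at most
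\[
C\int\big(\varepsilon_Lq_L\big)^{1/4}e^{-cq_L/2}\,dt\,du=C'\varepsilon_L^{1/4}(\det q_L)^{-1/2}.
\]
Finally $\det q_L$ is comparable to $\det\Sigma_L$, by \eqref{compare}.
\end{proof}

The last lemma passes from a fixed number of blocks to a fixed length.

\begin{lemma}\label{renewal}
Let $U$ be as above, let $j_0\ge0$, and let $h_n$ be the density of the measure
\[
\sum_{K\ge0}\PP\big(T_K=n-j_0,\ H_K+U\in\cdot\,\big).
\]
Then $\int(p_n/\lb-h_n)^+\,dy\to0$.
\end{lemma}

\begin{proof}
Fix $M\ge1$ and a large $L$. Put $j=n-j_0$ and
\[
\mathcal K_n=\big\{K:|K-n/\lb|\le M\sqrt n\big\},\qquad\mathcal E_n=\big\{y:|\Sigma_L^{-1/2}(y-nm_L/\lb)|\le M\sqrt n\big\}.
\]
The vector $J_K$ is $\mathcal V$-measurable, so
\[
h_n(y)\ge\sum_{K\in\mathcal K_n}\E\big[\mathfrak f_K(y-J_K,j)\,\mathbf 1_{\mathcal E_n}(y-J_K)\big].
\]
We make three replacements in the right side, and bound the $L^1$ error of each as $n\to\infty$.

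(1) Replace $\mathfrak f_K$ by $\mathfrak g_K$. The set $\mathcal K_n$ has $O(M\sqrt n)$ elements, and $\mathcal E_n$ has volume $CM^rn^{r/2}(\det\Sigma_L)^{1/2}$. By Lemma \ref{conditional}, the error is at most $CM^{r+1}\varepsilon_L^{1/4}+o(1)$. We obtain
\[
\sum_{K\in\mathcal K_n}\big(\mathfrak g_K(\cdot,j)\mathbf 1_{\mathcal E_n}\big)*\Law(J_K).
\]

(2) Replace $J_K$ by $J'_n$. Put $e=\PP(|F|>L)$. Both vectors are sums of i.i.d.\ copies of $F$ conditioned on $|F|>L$. The number of terms is binomial with parameters $(K,e)$ for $J_K$, and Poisson with mean $ne/\lb$ for $J'_n$. This binomial law is within $Ce$ of the Poisson law with mean $Ke$ in total variation \cite{BH}. Two Poisson laws with means $a$ and $a'$ are within $C|\sqrt a-\sqrt{a'}|$ of each other. Therefore
\[
\|\Law(J_K)-\Law(J'_n)\|_{\rm TV}\le CM\sqrt{\varepsilon_L}\qquad(K\in\mathcal K_n).
\]
The total mass of $\sum_K\mathfrak g_K(\cdot,j)$ over $\mathcal K_n$ is bounded, because $\Gamma_L(0,1)=\operatorname{Var}\ell>0$ does not depend on $L$. So the error is at most $CM\sqrt{\varepsilon_L}$.

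(3) Replace $\sum_{K\in\mathcal K_n}\mathfrak g_K(\cdot,j)\mathbf 1_{\mathcal E_n}$ by $\mathfrak n_n/\lb$. Let $(\hat R,\hat T)$ be centred Gaussian with covariance $\Gamma_L$ and density $\mathfrak g$. Put $K_0=n/\lb$, $y=nm_L/\lb+\sqrt{K_0}\,z$ and $s=(j-K\lb)/\sqrt{K_0}$. The sum over $K$ is a Riemann sum in $s$ with mesh $\lb/\sqrt{K_0}$. Uniformly for $y\in\mathcal E_n$,
\[
K_0^{r/2}\sum_{K\in\mathcal K_n}\mathfrak g_K(y,j)=\frac1{\lb}\int_{|s|\le M\lb^{3/2}}\mathfrak g\big(z+sm_L/\lb,\,s\big)\,ds+o(1).
\]
The integral over all $s\in\R$ is the density of $\hat R-\hat Tm_L/\lb$, whose covariance is $\lb\,\Sigma_L$. After rescaling, this density is $\mathfrak n_n$. The mass lost by restricting $s$ and $y$ is at most $C/M^2$, uniformly in $L$, by Chebyshev's inequality.

We have reached $\lb^{-1}\mathfrak n_n*\Law(J'_n)$. Use \eqref{Yside}, and let $n\to\infty$, then $L\to\infty$, then $M\to\infty$.
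\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
(1) We first prove \eqref{TV} for $Z_n=S_n^{x_*}$. Probability densities with compactly supported Fourier transform are dense among all probability densities in $L^1$. So we may take $U$ as in Lemma \ref{renewal}.

Apply Proposition \ref{regeneration} to $(A_k)_{k>m}$ with $E=\{G_m\cdot x_*\}$, and include the first $m$ letters in $W_0$. On $\{\ell(W_0)\le n-m\}$, let $K$ be the largest integer with $\ell(W_0)+T_K\le n-m$. Let $v$ be the word formed by the letters after $W_K$ up to time $n$. Then $\bA_{n,m}$ is a function of $(W_0,v)$. Define a measure on words by
\[
\beta=\sum_{a\ge0}\PP\big(\ell(W_1)>a,\ \text{the first $a+m$ letters of }(W_1,W_2,\dots)\in\cdot\,\big).
\]
Its total mass is $\lb$. By the independence of the blocks, the law of $(W_0,v,S_n^{x_*}+U)$ on this event is
\[
\PP(W_0\in dw_0)\,\beta(dv)\,h_n(y)\,dy,
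\]
where $h_n$ is the function of Lemma \ref{renewal} with $X_0=w_0\cdot x_*$, $y_0=\sigma(w_0,x_*)$ and $j_0=\ell(w_0)+\ell(v)$.

Compare this measure, whose mass is at most $1$, with the probability measure
\[
\Law(W_0)\otimes(\beta/\lb)\otimes\Law(Y_n).
\]
By Lemma \ref{renewal} and dominated convergence, the positive part of the second minus the first tends to zero in mass. Hence their distance in total variation tends to zero. So $\Law(\bA_{n,m},S_n^{x_*}+U)$ is asymptotically the product of a fixed law with $\Law(Y_n)$. That fixed law must be the first marginal, $\mu^{\otimes2m}$.

(2) Now let $Z_n$ be general. It suffices to treat large $m$. Take $\varepsilon$, $m$ and $b$ as in Lemma \ref{boundary}. The laws of $(\bA_{n,m},Z_n+U)$ and $(\bA_{n,m},S_n^{x_*}+b(\bA_{n,m})+U)$ differ in total variation by at most
\[
2\varepsilon+\sup_{|y|\le\varepsilon}\|\Law(U+y)-\Law(U)\|_{\rm TV},
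\]
which is small with $\varepsilon$. Because $Y$ has a nondegenerate Gaussian part, $\|\Law(Y_n+y)-\Law(Y_n)\|_{\rm TV}\to0$ uniformly for bounded $y$. With (1), this proves \eqref{TV}, uniformly in $x$.

(3) For \eqref{convex}, take $|U|\le1$. A Gaussian law with covariance $n\Sigma_*$ gives mass $O(n^{-1/2})$ to the $1$-neighbourhood of the boundary of a convex set, uniformly over all such sets \cite[Section 3]{BR}. The same is then true of $Y_n$, and \eqref{convex} follows from \eqref{TV}.
\end{proof}

\section{The proofs of Theorems \ref{local} and \ref{stone}}

By \eqref{defY}, $\re\Psi(t)$ is comparable to $\omega_\infty(t,0)$. We need one estimate on characteristic functions at a fixed time.

\begin{lemma}\label{fixedtime}
Let $Z_n$ be $S_n^x$ or $\kappa(G_n)$. For each $\tau>0$ there is $c>0$ such that, for every Lipschitz function $f$ on $\XX$,
\[
\big|\E\big[e^{i\ip t{Z_n}}f(G_n\cdot x)\big]\big|\le C_f\,e^{-cn\re\Psi(t)}\qquad(|t|\le\tau,\ x\in\XX).
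\]
\end{lemma}

\begin{proof}
Since $\re\Psi$ is bounded on $\{|t|\le\tau\}$, exponentially small errors can be ignored. We may assume $t\neq0$.

(1) Let $Z_n=S_n^x$. Use Proposition \ref{regeneration} with $E=\{x\}$, and put $K=\lfloor n/(8\lb)\rfloor$. The events $\{\ell(W_0)>n/4\}$ and $\{T_K>n/4\}$ are negligible. Condition on $W_0$, with $\ell(W_0)\le n/4$, and on $(W_k)_{k>K}$. For $j\le n/4$, let $v_j$ consist of the first $n-\ell(W_0)-j$ letters of $(W_{K+1},W_{K+2},\dots)$. Its length is at least $n/2$, so $v_j\cdot B$ has exponentially small diameter. Up to an exponentially small error, the conditional expectation has modulus at most $\sum_{j\le n/4}|\Pi_jf_j(W_0\cdot x)|$, where
\[
f_j=f(v_j\cdot x_*)\,e^{i\ip t{\sigma(v_j,\cdot)}},\qquad\Pi_j=\frac1{2\pi}\int_{-\pi}^\pi e^{-iuj}(P^\infty_{t,u})^K\,du .
\]
We have $\|f_j\|_t\le\|f\|_\infty$. The operator $\Pi_j$ is the part of $(P^\infty_{t,0})^K$ corresponding to $T_K=j$. By \eqref{LY} and Lemma \ref{fourier},
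\[
\|\Pi_j\|_t\le\min\big(\PP(T_K=j),\ CK^{-1/2}e^{-cK\omega_\infty(t,0)}\big).
\]
Bound the minimum by the geometric mean. The Cauchy--Schwarz inequality with the weights $1+(j-K\lb)^2/K$ gives $\sum_j\PP(T_K=j)^{1/2}\le CK^{1/4}$. This proves the claim.

(2) Let $Z_n=\kappa(G_n)$ and $n'=\lfloor n/2\rfloor$. Add to $E$ finitely many points whose $i$-th components include the canonical basis of $\R^{d_i}$, for each $i$. Suppose that $\ell(W_0)\le n/4$. By the definition of $\DD$, for $e\in E$ the difference $S_k^e-S_k^x$ changes by at most $C\theta^{n/4}$ between $k=n'$ and $k=n$. Moreover,
\[
\log\|H\|=\tfrac12\log\sum_l|He_l|^2+O(\gamma(H)),
\]
where $(e_l)$ is the canonical basis. Thus, outside a negligible event, $\kappa(G_n)-S_n^x$ is exponentially close to $\kappa(G_{n'})-S_{n'}^x$. Condition on the first $n'$ letters and apply (1) to the others.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
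Let $f\ge0$ be Lipschitz on $\XX$, and put
\[
\Delta_n(t)=\E\big[e^{i\ip t{Z_n}}f(G_n\cdot x)\big]-\nu(f)e^{-n\Psi(t)} .
\]
By Proposition \ref{contraction}, $f(G_n\cdot x)$ is close in $L^1$ to a function of $\bA_{n,m}$ when $m$ is large. Theorem \ref{main} with a Gaussian $U$ therefore gives $\eta_n:=\sup_{x,\,|t|\le1}|\Delta_n(t)|\to0$. By Lemma \ref{fixedtime} with $\tau=1$, there is $c\in(0,1]$, independent of $f$, such that
\[
|\Delta_n(t)|\le C_f\sqrt{\eta_n}\,e^{-2cn\re\Psi(t)}\qquad(|t|\le1).
\]
For any fixed $\tau$, the same lemma shows that $\Delta_n$ is exponentially small on $\{1\le|t|\le\tau\}$. On the other hand, by Plancherel's formula,
\[
\|p_{cn}\|_\infty\ge\|p_{cn}\|_2^2=(2\pi)^{-r}\int e^{-2cn\re\Psi(t)}\,dt .
\]
The last integral decays more slowly than any exponential, since $\Psi$ is continuous and $\Psi(0)=0$. Hence $\int_{|t|\le\tau}|\Delta_n|\,dt=o(\|p_{cn}\|_\infty)$, uniformly in $x$.

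Fourier inversion now proves the theorem for $\varphi(x',z)=f(x')k(z)$, where $k$ is continuous and integrable with compactly supported Fourier transform. We conclude by the usual approximation, as in Stone \cite{Sto}. A continuous compactly supported $k$ lies between two such functions $k^\pm$ with $\int(k^+-k^-)\le\varepsilon$, and
\[
\E(k^+-k^-)(Y_n-y)\le\varepsilon\|p_n\|_\infty\le\varepsilon\|p_{cn}\|_\infty .
\]
So the theorem holds for such $k$. In particular, $Z_n-y$ lies in a given compact set with probability $O(\|p_{cn}\|_\infty)$. Finally, any $\varphi$ is a uniform limit of linear combinations of products $f(x')k(z)$ with supports in a fixed compact set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stone}]
First, $N_n\to0$. Otherwise, along a subsequence and for every small $\eta$, there are $t_n$ with $|t_n|\le C\eta$ and $|N_n^Tt_n|=\eta$. By Lemma \ref{fixedtime}, the characteristic function of $N_n(\kappa(G_n)-b_n)$ at $t_n$ tends to $0$. This contradicts tightness.

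By Theorem \ref{main}, $N_n(Y_n-b_n)$ converges to $\rho$. So $\rho$ is operator-stable. Being full, it has a density \cite{Hud}, and it is infinitely divisible. Consequently
\[
\psi_n(t):=n\re\Psi(N_n^Tt)\to\psi_\infty(t):=-\log|\hat\rho(t)|
\]
locally uniformly, where $\psi_\infty$ is positive away from $0$ and tends to infinity at infinity. The vectors $N_{n+1}(Y_n-b_{n+1})$ also converge to $\rho$. By convergence of types \cite[Chapter 2]{MS}, $\|N_nN_{n+1}^{-1}\|\le C_0$ for some $C_0\ge1$.

Choose $a\ge2$ such that $\psi_\infty(at)\ge3\psi_\infty(t)$ for $1\le|t|\le C_0$. For small $s\ne0$, let $m$ be the first index such that $t=(N_m^T)^{-1}s$ has norm at least $1$. Then $|t|\le C_0$, and $m\to\infty$ as $s\to0$. Hence
\[
\frac{\re\Psi(as)}{\re\Psi(s)}=\frac{\psi_m(at)}{\psi_m(t)}\ge2
\]
for all small $s\neq0$. Away from $0$, $\re\Psi(s)$ is comparable to $|s|^2$. It follows that $\re\Psi(a^ks)\ge c\,2^k\re\Psi(s)$ for all $s$ and all $k\ge0$. Thus there is $\delta>0$ such that $\psi_n(t)\ge c|t|^\delta$ for $|t|\ge1$ and $n$ large.

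By Fourier inversion and dominated convergence, $\rho$ has a bounded and uniformly continuous density $p$, and
\[
\sup_z\Big|\frac{p_n(z)}{|\det N_n|}-p\big(N_n(z-b_n)\big)\Big|\to0,\qquad\|p_{cn}\|_\infty=O(|\det N_n|).
\]
Since $N_n\to0$, the result follows from Theorem \ref{local}.
\end{proof}

\section{The proof of Theorem \ref{domain}}

Assume the hypotheses of the theorem. Since the determinants are $\pm1$, we have $|\kappa(g^{-1})|\le C|\kappa(g)|$, and therefore
\begin{equation}\label{unimod}
|\kappa(hgh')-\kappa(g)|\le C\big(|\kappa(h)|+|\kappa(h')|\big).
\end{equation}
The following gain of moments is due to P\'eneau \cite{Pen2}. We include a short proof based on the blocks.

\begin{lemma}\label{gain}
Suppose that $\E|\kappa(A_1)|^q<\infty$ for some $q>0$. Let $q'\in(0,2]$ with $q'<2q$. There is $c_0\in\R^r$ such that
\[
n^{-1/q'}\Big(\kappa(G_n)-\sum_{k\le n}\kappa(A_k)-nc_0\Big)
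\]
is tight. If $q=2$, then $\E|F|^2<\infty$.
\end{lemma}

\begin{proof}
For a block $w=(g_1,\dots,g_m)$, put $\Delta(w)=F(w)-\sum_k\kappa(g_k)$. Let $\kappa_2(w)$ be the second largest of the numbers $|\kappa(g_k)|$, with $\kappa_2(w)=0$ if $m=1$. Apply \eqref{aligned}, and then \eqref{unimod} with $g$ the largest letter. This gives
\[
|\Delta(w)|\le C+Cm\,\kappa_2(w),\qquad|F(w)|\le C+\max_k|\kappa(g_k)|+Cm\,\kappa_2(w).
\]
By Part 3 of Proposition \ref{regeneration},
\[
Q(\ell\,\kappa_2>s)\le Q(\ell>\log^2s)+\sum_{m\le\log^2s}m^2\,\PP\big(|\kappa(A_1)|>s/\log^2s\big)^2 .
\]
So $\ell\kappa_2$ and $\Delta$ have moments of every order less than $2q$. The law of large numbers, applied to letters and to blocks, gives $\int\sum_k|\kappa(g_k)|^2\,dQ=\lb\,\E|\kappa(A_1)|^2$. This proves the last assertion.

By Lemma \ref{boundary}, we may replace $\kappa(G_n)$ by $S_n^{x_*}$. The block $W_0$ and the incomplete last block contribute tight terms. Indeed, the law of the latter is dominated by the finite measure $\beta$ of Section 3.2, with $m=0$. By \eqref{gordin}, it remains to bound
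\[
\max_{K\le n}\Big|\sum_{k\le K}\big(\Delta(W_k)+m_*-c_0\,\ell(W_k)\big)+\sum_{k\le K}\xi(W_k,X_{k-1})\Big| .
\]
Take $c_0=0$ if $q'<1$, and $c_0=(\E\Delta(W)+m_*)/\lb$ otherwise. The maximum of the first sum is of order $n^{1/q'}$ in probability, by the Marcinkiewicz--Zygmund law of large numbers if $q'<2$ and by Kolmogorov's inequality if $q'=2$. The second sum is a martingale with bounded increments, so its maximum is of order $\sqrt n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{domain}]
We use a classical fact. Suppose that the sums of i.i.d.\ vectors, centred and divided by $a_n$, converge to a law that is not a point mass. Then this law is stable with some index $\alpha\in(0,2]$, the sequence $(a_n)$ is regularly varying with index $1/\alpha$, and the summands have moments of every order less than $\alpha$. Moreover $a_n/\sqrt n\to\infty$ if their second moment is infinite. By \eqref{defY}, $Y_1$ and $F$ have the same finite moments.

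If $\E|\kappa(A_1)|^2<\infty$, then $Y_1$ has a finite nondegenerate covariance, by Lemma \ref{gain}. By Theorem \ref{main}, assertion 1 holds with $a_n=\sqrt n$.

Suppose from now on that $\E|\kappa(A_1)|^2=\infty$. Then $\E|Y_1|^2=\infty$, by Part 2 of Lemma \ref{insertion}. Assume assertion 1. By \eqref{convex}, $(Y_n-b_n)/a_n$ converges to the same law. By the fact just recalled and Part 2 of Lemma \ref{insertion},
\begin{equation}\label{three}
\begin{gathered}
(a_n)\text{ is regularly varying with index }1/\alpha,\qquad a_n/\sqrt n\to\infty,\\
\E|\kappa(A_1)|^q<\infty\quad\text{for all }q<\alpha .
\end{gathered}
\end{equation}
If instead $\kappa(A_1)$ is in a domain of attraction with norming sequence $(a_n)$, then \eqref{three} holds directly.

In both cases, apply Lemma \ref{gain} with $\alpha<q'<\min(2,2\alpha)$ if $\alpha<2$, and with $q'=2$ if $\alpha=2$. It gives
\[
\frac1{a_n}\Big(\kappa(G_n)-\sum_{k\le n}\kappa(A_k)-nc_0\Big)\to0\quad\text{in probability}.
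\]
So, after centring and division by $a_n$, one of $\kappa(G_n)$ and $\sum_{k\le n}\kappa(A_k)$ converges in law if and only if the other does, and the limits agree. By \eqref{three}, the choice $a_n=\sqrt n$ is impossible.
\end{proof}

\end{document}
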